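\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Ham}{\mathsf{Ham}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\core}{\mathit{core}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\dist}{\mathit{dist}}
\newcommand{\con}{\mathsf{c}}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Fully compressed approximate pattern matching\\ via lattice reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fully compressed approximate pattern matching asks for an alignment of minimum Hamming distance between a pattern and a text of length $N$, given by straight-line programs of total size $n$.
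Algorithms based on longest common extension queries pay for every mismatch, and the number of mismatches can be exponential in $n$.
We show that, once approximation is allowed, the cost of the problem is governed by lattice reduction.
There is a constant $c$ such that, for every $\gamma\ge\log^cN$, a $\gamma$-approximate alignment can be found in randomized time
$n^{O(1)}\,2^{O(\sqrt{\log N\log\log N}+\log N\log\log N/\log^2\gamma)}$, regardless of the number of mismatches.
In particular, a polylogarithmic factor takes $n^{O(1)}N^{o(1)}$ time.
Conversely, under the subexponential hardness of Learning With Errors, the factor $2^{(\log N)^\alpha}$ cannot be achieved in $n^{O(1)}2^{(\log N)^{1-2\alpha-\varepsilon}}$ time for any $\alpha<1/2$.
The two exponents agree for all $0<\alpha\le1/4$.
We also prove that every constant factor is NP-hard to achieve.
\end{abstract}

\section{Introduction}

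Let $T$ be a text of length $N$ and $P$ a pattern of length $m\le N$.
The \emph{cost} of a shift $s\in[0,N-m]$ is the Hamming distance $\cost(s)=\Ham(P,T[s..s+m))$, and $\OPT$ denotes the minimum cost.
Finding a shift of small cost is a classic use of longest common extension (LCE) queries, since one query jumps from a mismatch to the next~\cite{LV86}.

We study the \emph{fully compressed} version, in which $T$ and $P$ are given by straight-line programs (SLPs) of total size $n$.
Whether $\OPT=0$ can be decided in polynomial time~\cite{Jez15}.
Nishimoto et al.~\cite{NIIBT16} showed that the signature encoding of Mehlhorn et al.~\cite{MSU97} can be built directly from an SLP and answers LCE queries in polylogarithmic time.
With primitives of this kind, Charalampopoulos et al.~\cite{CKW20} decide whether $\OPT\le k$ in $\tilde O(nk^2)$ time.

This line of work does not help when there are many mismatches, and exact computation is then known to be hard.
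Lifshits~\cite{Lif07} proved that computing the cost of a single shift is \#P-complete.
Abboud et al.~\cite{ABBK17} showed that $\tilde O(\min\{N,nm\})$ time is conditionally optimal for computing $\OPT$.
Approximation gives fast algorithms on uncompressed strings~\cite{CGKKP20}, and its interplay with compression was studied by Ganesh et al.~\cite{GKLS22}, but the running times there remain polynomial in $N$.
We know of no earlier algorithm that approximates $\OPT$ within a subpolynomial factor in $n^{O(1)}N^{o(1)}$ time, and of no superconstant hardness of approximation.

The three theorems below address both questions.
A \emph{$\gamma$-approximation} is a shift $s$ with $\cost(s)\le\gamma\cdot\OPT$.
Randomized algorithms succeed with probability at least $2/3$.

\begin{theorem}[Approximation]\label{thm:alg}
There is a constant $c_0$ such that, for every $\gamma\ge\log^{c_0}N$, a randomized algorithm computes a $\gamma$-approximation in time
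\[
n^{O(1)}\cdot2^{O\left(\sqrt{\log N\log\log N}\;+\;\log N\log\log N/\log^2\gamma\right)}.
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lwe}
Assume the subexponential hardness of Learning With Errors (Hypothesis~\ref{hyp:lwe}).
Let $0<\alpha<1/2$ and $\varepsilon>0$.
No randomized algorithm computes a $2^{(\log N)^\alpha}$-approximation in $n^{O(1)}2^{(\log N)^{1-2\alpha-\varepsilon}}$ time, even for binary strings with $n=O(\log^2N)$.
\end{theorem}

\begin{theorem}[Constant factors]\label{thm:np}
For every constant $\gamma$, computing a $\gamma$-approximation is NP-hard, even for binary strings.
\end{theorem}

We add some remarks on these results and on the origin of the techniques.
\begin{itemize}
\item For $\gamma=\log^{c_0}N$, the time in Theorem~\ref{thm:alg} is $n^{O(1)}N^{O(1/\log\log N)}$.
For $\gamma=2^{(\log N)^\alpha}$ with $0<\alpha\le1/4$, it is $n^{O(1)}2^{(\log N)^{1-2\alpha+o(1)}}$, which matches Theorem~\ref{thm:lwe}.
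For $1/4<\alpha<1/2$ the bounds do not match, and we leave this range open.

\item By Theorem~\ref{thm:lwe}, polynomial time cannot give the factor $2^{(\log N)^{1/2-\varepsilon}}$.
So, under the hypothesis, no polynomial-time approximate analogue of signature encodings can find alignments within a polylogarithmic factor.

\item The algorithm learns from its mistakes.
From a shift with many mismatches it samples a Fourier frequency of the difference between the two strings.
The frequency yields a linear condition modulo one, which the bad shift violates and an optimal shift satisfies.
The next shift to try solves a closest vector problem.
The relevant lattice has rank $O(\log N/\log\gamma)$, and block reduction in that rank gives the term $\log N\log\log N/\log^2\gamma$.

\item Several ingredients adapt known ideas.
Section~\ref{sec:sample}, which is only a tool, combines top-down lists of tests~\cite{Pla94,LN26} with random subproducts~\cite{BCFLS95}, and sharpens a crude estimate in the spirit of Sinclair and Jerrum~\cite{SJ89}.
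Lemma~\ref{lem:freq} follows the gate-by-gate sampling principle of Bravyi et al.~\cite{BGL22}.
Lowering the rank with a short dual vector is Lenstra's idea~\cite{Len83}.
Packing a vector into one integer, as in Section~\ref{sec:lower}, is familiar from Diophantine approximation~\cite{Lag85} and from reductions for Learning With Errors~\cite{BLPRS13}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Strings and grammars}

Positions start at $0$.
For an interval $I$ of positions, $X[I]$ is the corresponding substring of $X$.
We write $e(x)=\exp(2\pi\mathrm{i}x)$, and $\fr{x}$ is the distance from a real $x$ to the nearest integer.
For an integer margin $M\ge0$, the \emph{core cost} of a shift is
\[
\core_M(s)=\bigl|\{t\in[M,m-M):P[t]\ne T[s+t]\}\bigr|.
\]

An SLP is a grammar with rules $V\to V'V''$ and $V\to a$ that generates exactly one string.
Its size is the number of rules.
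We remove useless rules, so that $\log N\le n=O(N)$.
We assume that $N$ exceeds a suitable constant, and put
\[
\ell=\lceil\log N\rceil,\qquad Z=n^{O(1)}2^{O(\sqrt{\ell\log\ell})}.
\]
The next lemma is standard; the appendix gives a proof.

\begin{lemma}\label{lem:slp}
Let $X$ be given by an SLP of size $n$.
The following can be done in polynomial time.
\begin{enumerate}
\item[(a)] Compute any character of $X$, or an SLP of size $O(n)$ for any substring.
\item[(b)] Mark at most $n$ positions so that, given an interval $I$ with $|I|\ge2$, we can find an interval $I'$ that contains a marked position and satisfies $X[I']=X[I]$.
\item[(c)] Given a letter $a$, an interval $I$, a rational $\theta$, and $k,b$ in unary, compute the sum of $t^ke(\theta t)$ over all $t\in I$ with $X[t]=a$, up to error $2^{-b}$.
\end{enumerate}
\end{lemma}

Real numbers are computed with $\ell^{O(1)}$ bits.
Our numerical comparisons have constant-factor slack at thresholds of at least $N^{-O(1)}$.
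When we sample in proportion to computed weights, their sum is at least $2^{-\ell^{O(1)}}$ except with probability $1/N$.
We therefore ignore rounding.

\subsection{Lattices}

For a lattice $\mathcal L$, let $\lambda_i(\mathcal L)$ be its $i$-th successive minimum in the Euclidean norm, and let $\mathcal L^*$ be its dual inside the span of $\mathcal L$.

\begin{lemma}[\cite{Sch87,Kan87,MV13}]\label{lem:bkz}
For $2\le\beta\le r$, the shortest and closest vector problems in a rational lattice of rank $r$ can be approximated within $r^{O(1)}\beta^{O(r/\beta)}$, in time $2^{O(\beta)}$ times a polynomial in the input size.
\end{lemma}

\begin{lemma}[\cite{Ban93}]\label{lem:transfer}
Every lattice of rank $r$ satisfies $\lambda_1(\mathcal L^*)\,\lambda_r(\mathcal L)\le r$.
\end{lemma}

\head{Learning With Errors.}
In LWE~\cite{Reg09} we receive polynomially many pairs $(A_i,b_i)$ with $A_i\in\ZZ_q^d$ uniform.
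We must distinguish two cases.
In the \emph{planted} case, $b_i=A_i\cdot x+e_i\bmod q$ for a secret $x$ and discrete Gaussian errors $e_i$ of width $2\sqrt d$.
In the \emph{uniform} case, the $b_i$ are uniform and independent.
When $\log q=\Theta(d^\kappa)$, the best known attacks take $2^{\tilde O(d^{1-\kappa})}$ time (see~\cite{APS15}).
We assume that this exponent is optimal.

\begin{hypothesis}\label{hyp:lwe}
For every $0<\kappa<1$ there are moduli $q=q(d)$ with $\log q=\Theta(d^\kappa)$ such that, for every $\varepsilon>0$, no randomized algorithm solves LWE with constant advantage in $2^{O(d^{1-\kappa-\varepsilon})}$ time.
\end{hypothesis}

\section{Sampling the mismatches of one alignment}\label{sec:sample}

Throughout this section, $X$ and $Y$ are strings of the same length, at most $N$, given by SLPs of size $O(n)$.
Let $\Delta=\Ham(X,Y)$.
We first estimate $\Delta$ crudely and then sharpen the estimate.

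\begin{lemma}\label{lem:crude}
For some $K=2^{O(\sqrt{\ell\log\ell})}$, we can compute in time $Z$ a number that lies in $[\Delta/K,K\Delta]$ with probability at least $1-N^{-3}$.
\end{lemma}

\begin{proof}
Let $B=2^{\lceil\sqrt{\ell\log\ell}\rceil}$ and $h=\lceil\ell/\log B\rceil$.
Extend both strings on both sides by $4B^h$ copies of a new letter, keeping the old positions.
A \emph{test} of scale $L$ is a pair $(x,y)$ of positions with a weight $\omega>0$.
Let $v(x,y)$ count the $t\in[0,L)$ with $X[x+t]\ne Y[y+t]$, and let $v^+(x,y)$ count such $t\in[-3L,4L)$.
For a list of tests put $W=\sum\omega v$ and $W^+=\sum\omega v^+$.
We start with the single test $(0,0)$ of scale $B^h$ and weight $1$, for which $W=W^+=\Delta$.

\head{One round.}
A round turns a list of scale $L$ into a list of scale $L/B$.
Fix powers of two $J=\Theta(\ell)$ and $C=B\ell^{O(1)}$ such that $C\ge2F$, where $F=6BJ\log C$.

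First, use Lemma~\ref{lem:slp}(b) to move $x$ and $y$ to within $4L$ of marked positions without changing $X[x-3L..x+4L)$ or $Y[y-3L..y+4L)$.
Partition the plane into square cells of side $\lceil L/(4C)\rceil$.
Only $O(n^2C^2)$ cells contain tests.
Split the tests with the same cell and weight into \emph{groups} of $C$ tests, plus at most one smaller group.

Consider a group $(x_i,y_i)_{i=1}^r$ of weight $\omega$, and put $d_i=y_i-x_i$.
Then $|d_i-d_j|<L/(2C)$ for all $i,j$.
For each $p=2^{-j}$ with $1\le j\le\max\{1,\lceil\log r\rceil\}$, repeat the following $J$ times.
Choose $o\in[1,r]$ uniformly, and let $S$ contain each index independently with probability $p$.
Put
\[
d_S=d_o+\sum_{i\in S}(d_i-d_o).
\]
For each of the two offsets $d\in\{d_o,d_S\}$, output the $3B$ tests $(x,x+d)$ of scale $L/B$ whose intervals $[x,x+L/B)$ tile $[x_1-L,x_1+2L)$.
They get weight $\omega/(pJ)$.
The extended windows of these tests lie inside those of $(x_1,y_1)$, so we never leave the padded strings.

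A group produces at most $F\le C/2$ tests.
All weights are powers of two, and only $\ell^{O(1)}$ different weights occur.
Hence the next list has at most half the length of the current one, plus $F\cdot n^2C^2\ell^{O(1)}$.
So every list has length at most $Z$.

\head{Two triangle inequalities.}
Let $u_\rho(d)$ count the $t\in[x_1-\rho L,x_1+L+\rho L)$ with $X[t]\ne Y[t+d]$.
Then $v(x_i,y_i)\le u_{1/2}(d_i)$ and $u_{5/2}(d_i)\le v^+(x_i,y_i)$.
The tests output for an offset $d$ satisfy $\sum v=u_1(d)$ and $\sum v^+\le7u_2(d)$.

We can walk from $X[t]$ to $Y[t+d_S]$ as follows: for each $i\in S$, cross to $Y$ with offset $d_i$ and back with offset $d_o$; finally cross with offset $d_o$.
The position in $X$ drifts by less than $L/2$.
A mismatch between the ends of the walk forces a mismatch at some step, so
\begin{equation}\label{eq:up}
u_2(d_S)\le u_{5/2}(d_o)+\sum_{i\in S}\bigl(u_{5/2}(d_i)+u_{5/2}(d_o)\bigr).
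\end{equation}
For $i\notin S$, we can also walk from $X[t]$ to $Y[t+d_i]$ using the offsets $d_{S\cup\{i\}}$, $d_S$ and $d_o$.
This gives
\begin{equation}\label{eq:down}
v(x_i,y_i)\le u_1(d_{S\cup\{i\}})+u_1(d_S)+u_1(d_o).
\end{equation}

\head{Upper bound.}
Let $V^+=\sum_iv^+(x_i,y_i)$.
By~\eqref{eq:up} and $p\ge1/(2r)$, one value of $p$ contributes to the new $W^+$, in expectation, at most
\[
(7\omega/p)(2V^+/r+2pV^+)\le42\,\omega V^+.
\]
So a round multiplies $\E W^+$ by at most $42\log C$.

\head{Lower bound.}
Let $v_1\ge\dots\ge v_r$ be the values $v(x_i,y_i)$, with sum $V$.
Some $k$ satisfies $kv_k\ge V/(1+\log C)$, and one of our values of $p$ satisfies $1/2\le kp\le1$.
Let $\mathcal H$ be the set of indices of the $k$ largest values.
Condition on $o$ and on $S_0=S\setminus\mathcal H$.
Call a repetition \emph{good} if $u_1(d_o)+u_1(d_S)\ge v_k/2$.

If $u_1(d_o)+u_1(d_{S_0})\ge v_k/2$, the repetition is good when $S\cap\mathcal H=\emptyset$, which has probability at least $1/4$.
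Otherwise, by~\eqref{eq:down}, it is good when $|S\cap\mathcal H|=1$, which has probability $kp(1-p)^{k-1}\ge1/8$.
Thus at least $J/16$ repetitions are good, except with probability $e^{-\Omega(J)}$.
They contribute at least $\omega kv_k/32$ to the new $W$.
By a union bound over all groups, with probability $1-1/N$ no round divides $W$ by more than $32(1+\log C)$.

After $h$ rounds the scale is $1$, and we compute $W\le W^+$ by random access.
By Markov's inequality, with probability at least $3/4$ it is within a factor $O(\ell)^h=2^{O(\sqrt{\ell\log\ell})}$ of $\Delta$.
We return the median of $O(\ell)$ runs.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $\varepsilon=\ell^{-O(1)}$. In time $Z$ we can
\begin{enumerate}
\item[(a)] estimate $\Delta$ within a factor $2$, with probability $1-N^{-c}$ for any fixed $c$;
\item[(b)] if $\Delta>0$, sample a mismatch position within total variation distance $\varepsilon$ of uniform.
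\end{enumerate}
\end{lemma}

\begin{proof}
For a dyadic interval $I$, let $\Delta(I)$ be its number of mismatches and $f(I)$ the estimate from Lemma~\ref{lem:crude}.
Estimates are computed when first needed.
With probability $1-O(N^{-2})$ all dyadic intervals would receive correct estimates.
We condition on such a choice of $f$.
If the whole range has estimate $0$, then $\Delta=0$.

Otherwise we maintain a list of weighted dyadic intervals, starting from the whole range with weight $1$.
At each level we split every interval in two and compute $\Phi=\sum\omega f(I)$.
We then draw $k$ intervals independently with probability $\omega f(I)/\Phi$, and give a drawn interval the weight $\Phi/(kf(I))$.
This preserves the expected weight of every interval with $f(I)>0$.

Let $V=\sum\omega\Delta(I)$ before the draws and $V'$ the same sum after them.
Each draw contributes at most $K\Phi/k\le K^2V/k$ to $V'$.
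Hence $\E[V'\mid V]=V$ and $\E[V'^2\mid V]\le(1+K^2/k)V^2$.
Put $\delta=\varepsilon/4$, assuming $\varepsilon\le1/2$, and take $k=O(K^2\ell/\delta^3)$.
By Chebyshev's inequality, the final total weight lies in $(1\pm\delta)\Delta$ with probability $1-\delta$.
Taking medians proves (a).

The final list consists of mismatch positions, and every mismatch has expected weight $1$.
Draw a position in proportion to its weight.
The probability that the total weight is accurate and a given mismatch is drawn is at most $1/((1-\delta)\Delta)$.
This proves (b).
\end{proof}

\section{Separating a bad shift from an optimal one}\label{sec:sep}

This section turns a shift of large core cost into a condition that a lattice can express.

\begin{definition}
A \emph{constraint} is a function on integers of the form
\[
\con(s)=\sqrt{g^2\fr{\vartheta s+\varphi}^2+\zeta^2(s-\sigma)^2}
\]
with rational parameters. We call $g$ its \emph{stiffness}.
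\end{definition}

\begin{lemma}[Separation]\label{lem:sep}
There is a constant $c_1$ with the following property.
We are given integers $R\ge1$ and $M\ge\ell^{c_1}R$, an interval $I$ of at most $R+1$ shifts, numbers $\tau,G\ge1$, and a shift $s\in I$ with $\core_M(s)\ge\ell^{c_1}G^2\tau$.
In time $Z$ we can output a constraint $\con$ or report failure.
For every fixed $s^*\in I$ with $\cost(s^*)\le\tau$, with probability at least $1-\ell^{-3}$ we output a constraint with
\[
\con(s^*)\le1,\qquad\con(s)\ge G,\qquad g\ge G.
\]
\end{lemma}

\subsection{Sampling a frequency}

For $f:\ZZ\to\mathbb R$ and an interval $J$, write $F_J(\theta)=\sum_{t\in J}f(t)e(\theta t)$ and $\|f\|_J^2=\sum_{t\in J}f(t)^2$.

\begin{lemma}\label{lem:freq}
Let $f\ne0$ be supported on an interval $J_b$ of length at most $2^b$, and let $Q=2^{b+1}$.
Suppose that we are given one position $t$ drawn with probability proportional to $f(t)^2$.
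With $O(b^2/\varepsilon)$ evaluations of sums $F_J(\theta)$, we can sample $\theta\in\frac1Q\ZZ/\ZZ$ with probability proportional to $|F_{J_b}(\theta)|^2$, up to total variation distance $\varepsilon$.
\end{lemma}

\begin{proof}
For $j=b-1,\dots,0$, cut $J_{j+1}$ along a grid of spacing $2^j$ with a uniformly random offset, and let $J_j$ be the piece that contains $t$.
The cuts are independent of $t$, so, given $J_j,\dots,J_b$, the position $t$ is distributed on $J_j$ in proportion to $f^2$.
We produce $\theta_0,\dots,\theta_b$ such that, given $J_j,\dots,J_b$, the frequency $\theta_j$ has the law
\[
\pi_j(\theta)=\frac{|F_{J_j}(\theta)|^2}{Q\,\|f\|_{J_j}^2}.
\]
This is a probability distribution by Parseval's identity.
Since $J_0=\{t\}$, we take $\theta_0$ uniform.

Let $L=2^j$ and $J=J_{j+1}$.
On $\frac1{4L}\ZZ/\ZZ$ define the probability distribution $\kappa(\xi)=|\sum_{u=0}^{L-1}e(\xi u)|^2/(4L^2)$.
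Then
\begin{equation}\label{eq:fejer}
\frac1L\sum_{y\in\ZZ}|F_{J\cap[y,y+L)}(\theta)|^2=\sum_\xi\kappa(\xi)\,|F_J(\theta+\xi)|^2 .
\end{equation}
Indeed, since $|J|\le2L$, both sides equal $\sum_{t,t'\in J}f(t)f(t')e(\theta(t-t'))\max\{0,1-|t-t'|/L\}$.

Given $J$, the piece $J_j$ is cut out by $[y,y+L)$ with probability $\|f\|^2_{J\cap[y,y+L)}/(L\|f\|_J^2)$.
So~\eqref{eq:fejer} says that, given $J_{j+1},\dots,J_b$, the frequency $\theta_j$ has the law of $\theta'-\xi$ for independent $\theta'\sim\pi_{j+1}$ and $\xi\sim\kappa$.
We sample from the posterior: choose $\xi$ in proportion to $\kappa(\xi)|F_J(\theta_j+\xi)|^2$, and put $\theta_{j+1}=\theta_j+\xi$.
Then $\theta_{j+1}$ has law $\pi_{j+1}$.

Finally, $\kappa(i/(4L))\le1/i^2$ for $0<|i|\le2L$.
Restricting each choice to $|i|\le\lceil2b/\varepsilon\rceil$ therefore changes the outcome with total probability at most $\varepsilon$.
\end{proof}

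\subsection{Proof of Lemma~\ref{lem:sep}}

Shifting a string multiplies its Fourier transform by a phase, which is what makes a lattice appear.
However, the part of $T$ under the pattern also changes with the shift.
We control this effect with a polynomial window.
After deleting a prefix of $T$, we may assume $I\subseteq[0,R]$.
The hypothesis implies $M<m$ and $G\le N$.

\head{Windows.}
Let $D=\Theta(\ell)$ be a sufficiently large even integer, and put
\[
H=8D^2\bigl\lceil20\sqrt{2D^2+1}\,\bigr\rceil R,\qquad
w(x)=(1-x^2/H^2)^{D/2},\qquad
\Omega=\sum_{|x|\le H}w(x)^2,
\]
where the sum is over integers.
For $c_1$ large enough, $M\ge(2\ell+4)H$.
For a letter $a$ and a shift $s'$, let
\[
\delta^a_{s'}(t)=[T[s'+t]=a]-[P[t]=a],\qquad
\Phi_{s'}(a,y,\theta)=\sum_{|t-y|\le H}w(t-y)\,\delta^a_{s'}(t)\,e(\theta t).
\]
A mismatch at $t$ makes $\delta^a_{s'}(t)^2=1$ for exactly two letters $a$.

\head{Sampling a window and a frequency.}
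Let $\Delta_i=\core_{M-2iH}(s)$ for $0\le i\le\ell+1$.
Since $1\le\Delta_0$ and $\Delta_{\ell+1}\le m$, some $i\le\ell$ has $\Delta_{i+1}\le2\Delta_i$.
Let $Y_i=[M-(2i+1)H,\,m-M+(2i+1)H)$.
A \emph{trial} does the following.
\begin{enumerate}
\item Choose $i\in[0,\ell]$ uniformly.
\item Choose a uniform mismatch $t$ among those counted by $\Delta_{i+1}$, using Lemma~\ref{lem:sample}.
\item Choose $a\in\{P[t],T[s+t]\}$ and $y\in[t-H,t+H]$ uniformly.
\item If $y\in Y_i$, accept with probability $w(t-y)^2$.
\end{enumerate}
Since $\Omega/H$ is at least a constant times $D^{-1/2}$, a trial accepts with probability at least a constant times $\ell^{-3/2}$.
We run up to $\ell^3$ trials and keep the first that accepts.
Given $i$, the triple $(a,y,t)$ with $y\in Y_i$ is distributed in proportion to $w(t-y)^2\delta^a_s(t)^2$.

Apply Lemma~\ref{lem:freq} to the function $t\mapsto w(t-y)\delta^a_s(t)$ on $[y-H,y+H]$.
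The required sums are provided by Lemma~\ref{lem:slp}(c).
Given $i$, we obtain $(a,y,\theta)$ with probability proportional to $|\Phi_s(a,y,\theta)|^2$.
The total variation error of all these steps can be made at most $\ell^{-4}$.

Put $A=|\Phi_s(a,y,\theta)|$ and $y_j=y+jH/(8D^2)$ for $|j|\le D^2$.
By Parseval's identity, the sum of $|\Phi_s|^2$ over all possible triples $(a,y,\theta)$ is at least $2Q\Omega\Delta_0$.
For each $j$, the sum of $|\Phi_{s^*}(a,y_j,\theta)|^2$ over these triples is at most $2Q\Omega\tau$.
Hence
\[
\E\Bigl[A^{-2}\sum_j|\Phi_{s^*}(a,y_j,\theta)|^2\Bigr]\le\frac{(2D^2+1)\,\tau}{\Delta_0}\le\frac{2D^2+1}{\ell^{c_1}G^2}.
\]
Let $r=A/(256G)$.
For $c_1$ large enough, Markov's inequality gives
\begin{equation}\label{eq:small}
\sum_j|\Phi_{s^*}(a,y_j,\theta)|^2\le(r/2)^2
\end{equation}
except with probability $\ell^{-4}$.
There are $O(N^3)$ possible triples, so also $A\ge N^{-3}$ except with probability $O(N^{-3})$.
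From now on we assume both events.

\head{Two polynomials.}
Define polynomials of degree at most $D$ in a variable $x$:
\[
p_T(x)=\sum_{|u-y|\le H}w(u-x)\,[T[u]=a]\,e(\theta u),\qquad
p_P(x)=\sum_{|t-y|\le H}w(t-x)\,[P[t]=a]\,e(\theta t).
\]
They are computable by Lemma~\ref{lem:slp}(c).
For a polynomial $f$ of degree at most $D$, let $\|f\|^2=\sum_j|f(y_j)|^2$.
For a point $q=(\phi,\sigma)\in\mathbb R\times[0,R]$, put
\[
\Psi(q)=e(\phi)\,p_T(\,\cdot+\sigma)-p_P .
\]
A shift $s'\in I$ corresponds to the point $q_{s'}=(-\theta s',s')$.

The value $\Psi(q_{s'})(y_j)$ consists of the same terms as $\Phi_{s'}(a,y_j,\theta)$, except that the summation ranges are moved by at most $H/4$.
The terms affected have $3H/4\le|t-y_j|\le5H/4$, where $|w(t-y_j)|\le(9/16)^{D/2}$.
For $D$ large enough, the two values differ by at most $N^{-7}$.
Together with~\eqref{eq:small}, this gives
\begin{equation}\label{eq:gap}
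\|\Psi(q_{s^*})\|\le r,\qquad\|\Psi(q_s)\|\ge A/2 .
\end{equation}

\head{Linearization.}
Let $\partial$ denote differentiation.
On $[y-H/8,y+H/8]$, the Markov brothers' inequality~\cite{BE95} gives $\|\partial f\|_\infty\le8D^2H^{-1}\|f\|_\infty$.
Every point of this interval is within $H/(16D^2)$ of some $y_j$, so $\|f\|_\infty\le2\|f\|$.
By the choice of $H$, the operator norm of $\partial$ is therefore at most $1/(10R)$.

Define a seminorm on $\mathbb R^2$, and a distance that reduces the first coordinate modulo one:
\[
|(\phi,\sigma)|=\|(2\pi\mathrm i\phi+\sigma\partial)\,p_T\|,\qquad
\dist(q,q')=\min_{z\in\ZZ}|q-q'+(z,0)|.
\]
We claim that, for all $q,q'\in\mathbb R\times[0,R]$,
\begin{equation}\label{eq:lin}
\tfrac13\dist(q,q')\le\|\Psi(q)-\Psi(q')\|\le2\dist(q,q').
\end{equation}
Write $q'=(\phi',\sigma')$ and $(\phi,\sigma)=q-q'+(z,0)$, and let $\mathsf Z=2\pi\mathrm i\phi+\sigma\partial$.
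On polynomials, translation by $\sigma$ is $\exp(\sigma\partial)$. Hence
\[
\Psi(q)-\Psi(q')=e(\phi')\exp(\sigma'\partial)\Bigl(\int_0^1\exp(u\mathsf Z)\,du\Bigr)\mathsf Z\,p_T .
\]
The operators $\exp(\pm\sigma'\partial)$ and the integral have norm at most $e^{0.1}$.
This holds for every $z$, which proves the upper bound.
For the lower bound, choose $z$ so that $|\phi|\le1/2$.
The integral then differs by at most $e^{0.1}-1$ in norm from the scalar $\int_0^1e(u\phi)\,du$, whose modulus is at least $2/\pi$.
Since $e^{-0.1}(2/\pi-e^{0.1}+1)>1/3$, the claim follows.

By~\eqref{eq:gap}, $A/4\le\|\Psi(q_s)-\Psi(q_{s^*})\|\le2e^{0.1}\|p_T\|$, so $\|p_T\|\ge A/10$.
Completing the square gives
\[
|(\phi,\sigma)|^2=\alpha^2(\phi+\beta\sigma)^2+\eta^2\sigma^2
\]
with computable reals $\alpha=2\pi\|p_T\|\ge A/2$, $\beta$ and $\eta$.

\head{Finding a center.}
We look for a point $q_0$ with $\|\Psi(q_0)\|\le4r$.
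Suppose that the current point $q$ has $\rho=\|\Psi(q)\|>4r$.
By~\eqref{eq:gap} and~\eqref{eq:lin}, $\dist(q,q_{s^*})<4\rho$.
In the coordinates $(\alpha(\phi+\beta\sigma),\eta\sigma)$, the points of $\mathbb R\times[0,R]$ within $4\rho$ of $q$ form a disk cut by a strip.
We compute $O(1)$ points of this set that cover it with radius $\rho/10$.
By~\eqref{eq:lin}, one of them has $\|\Psi\|\le r+\rho/5<\rho/2$, and we move to it.
If there is no such point, we report failure.
Starting from $(0,0)$, we reach $q_0$ in $\ell^{O(1)}$ steps.

\head{The constraint.}
Put $\con(s')=\dist(q_{s'},q_0)/(16r)$.
This is a constraint with $\vartheta=\beta-\theta$ and stiffness $g=\alpha/(16r)\ge8G$.
By~\eqref{eq:gap} and~\eqref{eq:lin},
\[
\con(s^*)\le\frac{3(r+4r)}{16r}=\frac{15}{16},\qquad
\con(s)\ge\frac{A/2-4r}{32r}\ge2G .
\]
The slack allows us to round the parameters to rationals with $\ell^{O(1)}$ bits. \qed

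\section{Approximation algorithm}\label{sec:alg}

This section proves Theorem~\ref{thm:alg}.
We may assume $\gamma\le2^{\sqrt\ell}$, since the stated time bound is already $Z$ at that value.
Put
\[
U=\lfloor\gamma^{1/12}\rfloor,\qquad G=U^5,\qquad\mu=2\lceil\ell^{c_1}\rceil U^2 .
\]
By the choice of $c_0$, we can make $U$ exceed any fixed power of $\ell$.

\subsection{Searching one block of shifts}

\begin{lemma}\label{lem:probe}
Let $\tau\ge1$, and let $s_0$ and $\rho\ge1$ be integers such that $I=[s_0-U^2\rho,s_0+U^2\rho]$ is contained in $[0,N-m]$.
In time $Z\cdot2^{O(\ell\log\ell/\log^2U)}$ we can return a shift in $I$ or report failure, with these guarantees.
\begin{enumerate}
\item[(a)] With probability $1-N^{-c}$ for any fixed $c$, a returned shift $s$ has $\core_{\mu\rho}(s)\le4\ell^{c_1}G^2\tau$.
\item[(b)] If some $s^*$ has $|s^*-s_0|\le\rho$ and $\cost(s^*)\le\tau$, a shift is returned with probability $1-O(\ell^{-2})$.
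\end{enumerate}
\end{lemma}

\begin{proof}
Given constraints $\con_1,\dots,\con_j$, associate with integers $s,z_1,\dots,z_j$ the vector
\[
\Bigl(\frac{s-s_0}{\rho},\ \bigl(g_i(\vartheta_is+\varphi_i+z_i),\ \zeta_i(s-\sigma_i)\bigr)_{i=1}^j\Bigr).
\]
These vectors form a coset of a lattice of rank $j+1$.
We maintain a subcoset $\mathcal A=v_0+\mathcal L$, starting with $j=0$ and all integers $s$.
We perform at most $2\ell$ iterations of the following steps.
Lattice problems are solved within a factor $U$.

\begin{enumerate}
\item While $\mathcal L\ne\{0\}$, compute an approximately shortest nonzero $w\in\mathcal L^*$.
If $\|w\|\ge1/(2\ell)$, leave the loop.
Otherwise restrict $\mathcal A$ to the vectors $v$ with $|w\cdot v|<1/2$.
As $w\cdot v$ is constant modulo one on $\mathcal A$, this lowers the rank by one or makes $\mathcal A$ empty.
In the latter case, fail.
\item Compute an approximately shortest $v\in\mathcal A$; this is a closest vector problem.
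Fail if $\|v\|>U^2$.
Otherwise its shift $s$ lies in $I$, and $\con_i(s)\le U^2$ for all $i$.
\item Estimate $\core_{\mu\rho}(s)$ within a factor $2$ by Lemma~\ref{lem:sample}.
If the estimate is at most $2\ell^{c_1}G^2\tau$, return $s$.
\item Otherwise apply Lemma~\ref{lem:sep} with $R=2U^2\rho$ and $M=\mu\rho$.
Fail unless it gives a constraint of stiffness at least $G$.
Append the two new coordinates to every vector of $\mathcal A$, for every value of the new integer $z_{j+1}$.
This raises the rank by one.
\end{enumerate}
Step 3 ensures (a).

\head{The rank stays small.}
Let $r\le2\ell+1$ be the rank after Step 1, and suppose $r\ge1$.
Then $\lambda_1(\mathcal L^*)\ge1/(2\ell U)$.
By Lemma~\ref{lem:transfer}, $\mathcal L$ has $r$ independent vectors of norm at most $2r\ell U$.
Their $U^r$ combinations with coefficients in $[0,U)$ have norms and pairwise distances at most $2r^2\ell U^2<G$.

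A nonzero vector of $\mathcal L$ with first coordinate zero has a coordinate that is a nonzero multiple of some $g_i$.
Its norm is thus at least $G$.
So the $U^r$ combinations have distinct first coordinates.
These are multiples of $1/\rho$ in $(-G,G)$, whence $U^r\le2G\rho\le N^2$.

All lattices that we handle therefore have rank at most $2\ell/\log U+1$.
By Lemma~\ref{lem:bkz}, a block size $\beta=O(\ell\log\ell/\log^2U)$, or the rank itself if that is smaller, achieves the factor $U$.
All coordinates have a common denominator of $\ell^{O(1)}$ bits, and keeping the bases reduced keeps all numbers of polynomial length.
This proves the time bound.

\head{Few iterations suffice.}
Fix $s^*$ as in (b).
With probability $1-O(\ell^{-2})$, all estimates are correct and all calls of Lemma~\ref{lem:sep} succeed for $s^*$.
Then the shortest vector associated with $s^*$ has norm at most $\sqrt{2\ell+1}\le\ell$.
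Step 1 never removes it, and Step 2 finds a vector of norm at most $U\ell\le U^2$.
So the procedure does not fail early.

Suppose that none of the $2\ell$ iterations returns.
Let $s_j$ be the shift tried in iteration $j$, and put $d_j=s_j-s^*$.
The function $\nu_j(d)=\sqrt{g_j^2\fr{\vartheta_jd}^2+\zeta_j^2d^2}$ is symmetric and subadditive, and it satisfies
\[
|\con_j(s)-\con_j(s')|\le\nu_j(s-s')\le\con_j(s)+\con_j(s').
\]
Hence $\nu_j(d_j)\ge G-1$, while $\nu_j(d_i)\le U^2+1$ for $i>j$.

If two subsets of the $d_i$ had the same sum, let $j$ be the least index in their symmetric difference.
We would get $G-1\le\nu_j(d_j)\le2\ell(U^2+1)$, which is false.
So the $2^{2\ell}\ge N^2$ subset sums are distinct.
But they lie in an interval of length at most $2\ell N$, a contradiction.
\end{proof}

\subsection{The margins of the pattern}

Lemma~\ref{lem:probe} ignores both ends of the pattern.
The next lemma shows that this is harmless for shifts that have good shifts far away on both sides.

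\begin{lemma}\label{lem:margin}
Let $M\le m/8$.
Let $u,v,s,s^*$ be shifts with $\core_M$ at most $\kappa$, such that $v-u\le m/8$ and $s,s^*\in[u+M,v-M]$.
Then $\cost(s)\le\cost(s^*)+9\kappa$.
\end{lemma}

\begin{proof}
For $t\in[m-M,m)$, put $y=t+s-v$ and $y^*=t+s^*-v$.
Both lie in $[M,m-M)$, and $s^*+y=s+y^*$.
Consider the chain
\[
T[s+t],\quad P[y],\quad T[s^*+y],\quad P[y^*],\quad T[s^*+t].
\]
Consecutive letters are compared in the core of the shifts $v$, $s^*$, $s$ and $v$, in this order.
So $T[s+t]\ne T[s^*+t]$ for at most $4\kappa$ such $t$.
The same argument with $u$ in place of $v$ handles $t\in[0,M)$.
The core of $s$ adds at most $\kappa$ mismatches.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
If $P$ occurs in $T$, we find an occurrence in polynomial time~\cite{Jez15}.
Otherwise $\OPT\ge1$, and we may assume $m\ge2$.
By Lemma~\ref{lem:slp}(b), some optimal shift $s^*$ lies in $(p-m,p]$ for a marked position $p$ of $T$.
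We cover these shifts by $O(n)$ intervals $\mathcal S\subseteq[0,N-m]$, each of diameter at most $m/8$.
For every such $\mathcal S$ and every $\tau=1,2,4,\dots,2^\ell$, we collect \emph{candidates} as follows.

If $m<8\mu$, all shifts of $\mathcal S$ are candidates.
Otherwise let $\rho$ be the largest power of two with $\mu\rho\le m/8$.
We start with the list of all $O(\mu)$ blocks $[s_0,s_0+\rho)$, with $\rho\mid s_0$, that meet $\mathcal S$.
A block is \emph{inner} if $[s_0-U^2\rho,s_0+U^2\rho]\subseteq\mathcal S$.
One round does the following.
\begin{enumerate}
\item Apply Lemma~\ref{lem:probe} to every inner block.
Every returned shift becomes a candidate, and its block is called \emph{successful}.
\item Keep the blocks that are not inner, together with the leftmost $\mu+2U^2$ and the rightmost $\mu+2U^2$ successful blocks.
\item If $\rho=1$, the kept shifts become candidates and we stop.
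Otherwise halve $\rho$ and replace the kept blocks by their halves that meet $\mathcal S$.
\end{enumerate}
Only $O(U^2)$ blocks are not inner, so the list always has $O(\mu)=2^{O(\sqrt\ell)}$ blocks.
At the end we estimate the cost of every candidate within a factor $2$, and output the one with the smallest estimate.
The running time is as claimed.

Consider the run with $s^*\in\mathcal S$ and $\OPT\le\tau<2\OPT$.
Put $\kappa=4\ell^{c_1}G^2\tau$.
With probability $1-O(1/\ell)$, all estimates are correct, guarantee (a) of Lemma~\ref{lem:probe} always holds, and the block of $s^*$ is successful whenever it is inner.
If this block is always kept, then $s^*$ is a candidate.

Otherwise it is dropped in some round, although it returned a shift $s$.
Then at least $\mu+2U^2$ successful blocks lie on each side of it.
Let $u$ and $v$ be the shifts returned by the leftmost and the rightmost of them.
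With $M=\mu\rho$ we have $u\le s_0-U^2\rho-M$ and $v\ge s_0+U^2\rho+M$, and all four shifts lie in $\mathcal S$.
Lemma~\ref{lem:margin} gives $\cost(s)\le\OPT+9\kappa$.

In both cases the output has cost at most $4(\OPT+9\kappa)=O(\ell^{c_1}U^{10})\cdot\OPT\le\gamma\cdot\OPT$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Theorems~\ref{thm:lwe} and~\ref{thm:np} follow from one construction, in which a shift encodes a point of a torus.

\subsection{Encoding linear forms by rotation words}

Let $\Lambda\ge4$ be a power of two.
For integers $a,c$ with $a$ odd, the \emph{rotation word} $R_{a,c}$ has length $\Lambda$ and letters
\[
R_{a,c}[t]=\lfloor2(at+c)/\Lambda\rfloor\bmod2 .
\]
The map $t\mapsto at$ permutes $\ZZ_\Lambda$, and each letter indicates a half circle.
Hence
\begin{equation}\label{eq:rot}
\Ham(R_{a,c},R_{a,c'})=2\Lambda\,\fr{(c-c')/\Lambda}.
\end{equation}
The following fact is proved in the appendix.

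\begin{lemma}\label{lem:rot}
An SLP of size $O(\log\Lambda)$ for $R_{a,c}$ can be built in polynomial time.
\end{lemma}

\begin{lemma}\label{lem:encode}
Let $A\in\{0,\dots,q\}^{k\times d}$, $b\in\mathbb Q^k$ and $0<\delta\le1/2$.
For $u\in[0,1)^d$ put $F(u)=\sum_{i=1}^k\fr{A_i\cdot u-b_i}$.
In polynomial time we can build binary strings $T,P$ and a number $\Lambda$ such that:
\begin{enumerate}
\item[(a)] there are $S\le(2dq/\delta)^d$ shifts, $\log N=O(d\log(dq/\delta)+\log k)$, and $n=O(k\log N)$;
\item[(b)] every shift $s$ determines a point $u(s)$, independent of $b$ and computable in polynomial time, with $|\cost(s)/(2\Lambda)-F(u(s))|\le k\delta$;
\item[(c)] for every $u$ there is a shift $s$ with $F(u(s))\le F(u)+k\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the least power of two that is at least $dq/\delta$, and let $S=D^d$.
Let $\Lambda$ be the least power of two that is at least $4S/\delta$.
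Put
\[
a_i=1+\Lambda\sum_{j=1}^dA_{ij}D^{-j},\qquad c_i=\lfloor\Lambda b_i\rfloor,\qquad u(s)=(sD^{-j}\bmod1)_{j=1}^d .
\]
Each $a_i$ is odd.
Define
\[
T=R_{a_1,0}\cdots R_{a_k,0}\,0^{S-1},\qquad P=R_{a_1,c_1}\cdots R_{a_k,c_k}.
\]
Lemma~\ref{lem:rot} gives (a).

At a shift $s\in[0,S)$, the $i$-th block of $P$ faces a word that agrees with $R_{a_i,a_is}$ except in its last $s$ positions.
By~\eqref{eq:rot}, $\cost(s)/(2\Lambda)$ is within $kS/(2\Lambda)$ of $\sum_i\fr{(a_is-c_i)/\Lambda}$.
Modulo one, $(a_is-c_i)/\Lambda$ differs from $A_i\cdot u(s)-b_i$ by at most $S/\Lambda$.
This proves (b).

For (c), let $s$ have the base-$D$ digits $\lfloor Du_1\rfloor,\dots,\lfloor Du_d\rfloor$, least significant first.
Then $|u(s)_j-u_j|\le1/D$ for all $j$, so each linear form changes by at most $dq/D\le\delta$.
\end{proof}

\subsection{Theorem~\ref{thm:lwe}}

\begin{proof}[Proof of Theorem~\ref{thm:lwe}]
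We may assume $\varepsilon<1-2\alpha$.
Let $\kappa<1$ be slightly larger than $\kappa_0=\alpha/(1-\alpha)$, and let $q$ be as in Hypothesis~\ref{hyp:lwe}.
Take $k=\lceil16d\ln(2dq^2)\rceil$ LWE samples $(A_i,b_i)$.
Apply Lemma~\ref{lem:encode} to $A$ and $b/q$ with $\delta=1/q$.
Then $\log N=\Theta(d^{1+\kappa})$ and $n=O(\log^2N)$.
Run the supposed algorithm, and answer ``planted'' if its shift $s$ satisfies $F(u(s))<k/32$.

In the uniform case, fix $s$.
The terms of $F(u(s))$ are independent, and each is at least $1/8$ with probability at least $1/2$.
By Hoeffding's inequality, $F(u(s))\ge k/32$ except with probability $e^{-k/8}\le S^{-2}$.
So, with probability $1-o(1)$, no shift passes the test.

In the planted case, all errors satisfy $|e_i|\le d$ with probability $1-o(1)$.
Then $F(x/q)\le kd/q$, and so $\OPT/(2\Lambda)\le k(d+2)/q$.
A $\gamma$-approximation $s$ therefore has
\[
F(u(s))\le\gamma k(d+2)/q+k/q .
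\]
Since $\alpha(1+\kappa)<\kappa$, the factor $\gamma=2^{(\log N)^\alpha}$ is $q^{o(1)}$.
Hence $s$ passes the test for large $d$.

The distinguisher runs in $2^{O(d^{(1+\kappa)(1-2\alpha-\varepsilon)})}$ time.
We have $(1+\kappa_0)(1-2\alpha)=1-\kappa_0$.
So, for $\kappa$ close enough to $\kappa_0$, the exponent of $d$ is smaller than $1-\kappa$.
This contradicts the hypothesis.
\end{proof}

\subsection{Theorem~\ref{thm:np}}

\begin{proof}[Proof of Theorem~\ref{thm:np}]
In the nearest codeword problem we are given $A\in\mathbb F_2^{k_0\times d}$ and $b\in\mathbb F_2^{k_0}$, and we minimize $\Ham(Ax,b)$.
Approximating the optimum $\Delta$ within any constant factor is NP-hard~\cite{ABSS97}.
We may assume $\Delta\ge1$.
Apply Lemma~\ref{lem:encode} with $q=2$, $k=k_0(d+1)$ and $\delta=1/(16k)$ to
\[
F(u)=\sum_{i=1}^{k_0}\fr{A_i\cdot u-b_i/2}+k_0\sum_{j=1}^d\fr{2u_j}.
\]
For $x\in\{0,1\}^d$ we have $F(x/2)=\Ham(Ax,b)/2$.
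Rounding any $u$ to the nearest such point modulo one does not increase $F$: the first sum grows by at most half of the second, and the second vanishes.

A $\gamma$-approximation $s$ has $F(u(s))\le\gamma(\Delta/2+1/8)+1/16\le\gamma\Delta$.
Rounding $u(s)$ thus yields a codeword at distance at most $2\gamma\Delta$.
\end{proof}

\section{Applications}\label{sec:app}

We close with three consequences of Theorem~\ref{thm:alg}.
Let $t(n,N,\gamma)$ denote its time bound, with $\gamma\ge4\log^{c_0}(2N)$.
The success probability can be amplified by repetition, comparing the outputs with Lemma~\ref{lem:sample}; this costs a constant factor in $\gamma$, which we absorb by enlarging $c_0$.

\begin{theorem}
Given LZ77 factorizations without self-references of $T$ and $P$, with $z$ factors in total, we can compute a $\gamma$-approximation in time $t(z\log N,N,\gamma)$.
\end{theorem}
\begin{proof}
Convert the factorizations to SLPs of size $O(z\log N)$~\cite{Ryt03}.
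\end{proof}

\begin{theorem}
Given SLPs of total size $n$ for two strings $X,Y$ of length $N$, we can find in time $t(n,N,\gamma)$ a cyclic rotation of $Y$ whose Hamming distance from $X$ is within a factor $\gamma$ of the minimum.
\end{theorem}
\begin{proof}
Take $P=X$ and $T=YY$.
\end{proof}

\begin{theorem}
Given $k\ge0$, let $L_k$ be the length of the longest prefix of $P$ that occurs in $T$ with at most $k$ mismatches.
In time $t(n,N,\gamma)$ we can find a prefix of length at least $L_k$ and an occurrence of it with at most $\gamma k$ mismatches.
\end{theorem}
\begin{proof}
Use binary search on the length.
For each tested prefix, compute a $(\gamma/4)$-approximation and estimate its cost within a factor $2$.
Accept if the estimate is at most $\gamma k/2$.
Every tested length at most $L_k$ is accepted, and every accepted shift has cost at most $\gamma k$.
\end{proof}

\section{Appendix: Omitted proofs}

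\subsection{Proof of Lemma~\ref{lem:slp}}
\begin{proof}
Compute the lengths of all variables.
For (a), a character is found by descending the derivation tree.
A substring is the concatenation of the $O(n)$ variables that hang off the paths to its two ends.

Part (b) is the usual string attractor of a grammar~\cite{KP18}.
For each rule $V\to V'V''$, mark the first position of $V''$ within the leftmost occurrence of $V$.
Given $I$, descend to the lowest node that covers it.
The interval meets both children of this node, so its translate into the leftmost occurrence of the same variable contains a marked position.

For (c), compute the sums for all exponents up to $k$, bottom-up on an SLP for $X[I]$.
Moving a string by an offset $x$ replaces $t^ke(\theta t)$ by $e(\theta x)\sum_j\binom kjx^{k-j}t^je(\theta t)$.
Each rule magnifies errors by at most $2^{O(kn+n)}$, so polynomially many bits suffice.
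\end{proof}

\subsection{Proof of Lemma~\ref{lem:rot}}
\begin{proof}
Since $a$ is invertible modulo $\Lambda$, the word $R_{a,c}$ is a cyclic rotation of $R_{a,0}$.
By Lemma~\ref{lem:slp}(a), it suffices to treat $c=0$.

Put $H=\Lambda/2$.
The increments $\lfloor a(t+1)/H\rfloor-\lfloor at/H\rfloor-\lfloor a/H\rfloor$, for $0\le t<\Lambda$, form two copies of the Christoffel word of length $H$ with $a\bmod H$ ones.
This word is the image of a letter under a composition of morphisms $(0,1)\mapsto(0,0^j1)$ and $(0,1)\mapsto(01^j,1)$, with exponents $j$ given by Euclid's algorithm~\cite{BLRS08}.
Each morphism costs $O(1+\log j)$ rules, for a total of $O(\log\Lambda)$.

Finally, $R_{a,0}[t]$ is the parity of $t\lfloor a/H\rfloor$ plus the sum of the first $t$ increments.
So $R_{a,0}$ is the output of a two-state transducer on the increments.
Two copies of every variable, one for each initial state, give its SLP.
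\end{proof}

\end{document}
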